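\documentclass{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sh}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{rhp}{Riemann-Hilbert Problem}[section]
\newenvironment{remark}{\par\smallskip$\triangleleft$\,\,{\bf Remark:}}{$\triangleright$\par\smallskip}

\title[Bulk limits for continuous potentials]
{A necessary and sufficient condition for sine kernel universality, and the
bulk limits of unitary ensembles with continuous potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

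\begin{document}
\begin{abstract}
We determine when the unitary ensemble with weight $e^{-nV}$, on the line or on
the unit circle, has the local statistics of the sine process. The potential $V$
is only assumed continuous, so its equilibrium measure may be singular. On an
interval inside the support, universality holds in measure with respect to the
energy if and only if the quantile function $q$ of the equilibrium measure
satisfies $(q(t+h)-q(t))/(q(t)-q(t-h))\to1$ in measure. When this fails, no
change of variables restores the sine process. It follows that the Zygmund class
is the exact smoothness threshold for universality. We also find what replaces
the sine kernel. Whenever the blow-ups of the equilibrium problem have a
nondegenerate limit, the correlation kernel converges to a projection defined by
a scalar Riemann-Hilbert problem. This gives a continuum of new bulk
universality classes.
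\end{abstract}
\maketitle

\section{Introduction}
\subsection{Universality for exponentially varying weights.}
The bulk universality conjecture says that the eigenvalues of a random Hermitian
matrix with density proportional to $e^{-n\tr V(M)}$, viewed on the scale of
their spacing, form the sine process whatever $V$ may be. It was proved by
Pastur and Shcherbina \cite{PS} for potentials with three derivatives. The
steepest descent method for Riemann-Hilbert problems gave it for quartic $V$ in
\cite{BI} and for all real analytic $V$ in \cite{DKMVZ}. McLaughlin and Miller
\cite{MM1} introduced the $\overline\partial$ version of that method in order to
remove analyticity, and they named universality for general nonanalytic weights
as a goal. In \cite{MM2} they treated potentials with two Lipschitz derivatives.

Levin and Lubinsky \cite{LL1} went further using the comparison method of
\cite{Lub1}. Near the point in question they need only that $V'$ be continuous
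and that the equilibrium measure have a positive continuous density. In
\cite{LL2} they proved universality in measure for certain perturbations
$g_ne^{-nV}$ of exponential weights. All of these results are sufficient
conditions, and in all of them the equilibrium measure has a density.

More is known for polynomials orthogonal with respect to a \emph{fixed} measure.
The sine kernel appears in measure \cite{Lub3}, and indeed almost everywhere
\cite{ELS}, on the absolutely continuous part. It can also appear for singular
measures \cite{Breuer}. Eichinger, Luki\'c, and Woracek \cite{ELW} characterized
its appearance at a point by the tangent measures of the measure of
orthogonality, and new limits for self-similar fixed measures were recently
found in \cite{EKLY}. These theorems concern one measure and its Weyl function,
and they do not apply to weights that change with $n$.

In this paper we give a necessary and sufficient condition for the varying
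weight $e^{-nV}$ with $V$ an arbitrary continuous function, and we compute the
limits that occur in place of the sine kernel. We know of no earlier result on
bulk statistics in the presence of a singular equilibrium measure for such
weights.

\subsection{The essence of the method.}
In \cite{MM1} the equilibrium measure enters through an oscillatory factor
$e^{in\kappa}$, where $\kappa/2\pi$ is its distribution function. It is observed
there that the monotonicity of $\kappa$ matters more than its analyticity. We
keep only the monotonicity. If the support has no gaps, the weighted polynomials
of degree less than $n$ solve the scalar problem $f_+=e^{in\kappa}f_-$ in Hardy
spaces. This problem makes sense for the distribution function of any measure
$\nu$, and limits of solutions are solutions. So every local limit of the
correlation kernel is dominated by the projection $K_\nu$ onto the solutions of
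a limiting problem.

Equality is proved by counting. On average $K_\nu$ carries at most one particle
per unit of mass, while the ensemble has exactly one. The difficulty is that
particles might be lost in the limit to the small part of the measure that is
badly behaved. For example, a mass $3/5$ concentrated near a point makes the
weight nearly nonintegrable there, and can capture a whole eigenvalue. We
control this loss by an absolute bound on the expected number of eigenvalues in
a ring of small mass, valid however large the ratio of the radii may be.

For the converse we use the fact that $(x-y)K(x,y)$ has rank two. It implies
that the cross-ratio of four points can be read from the normalized kernel. Thus
the eigenvalue process remembers the affine structure of the line, even after an
arbitrary monotone change of variables.

Some of these ideas have precedents. Normal families and limiting reproducing
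kernel spaces were brought to universality by Lubinsky \cite{Lub2}. An upper
bound is played against the total mass in \cite{ALS,Berman}. Our solution spaces
are Toeplitz kernels of the kind studied in \cite{MP}, and the counting of their
dimensions is in the spirit of Landau \cite{Landau}.

\subsection{Unitary ensembles and equilibrium measures.}
The following is in force throughout.
\begin{assumption}\label{ass:V}
The function $V:\R\to\R$ is continuous, and $V(x)-\log(1+x^2)$ has a limit in
$(-\infty,+\infty]$ as $|x|\to\infty$.
\end{assumption}
The eigenvalues $x_1,\dots,x_n$ have joint density proportional to
\begin{equation}\label{eq:ensemble}
\prod_{j<k}(x_j-x_k)^2\prod_{j}e^{-nV(x_j)}\,.
\end{equation}
They form a determinantal process. Its kernel $K_n$ is that of the orthogonal
projection of $L^2(\R)$ onto the functions $Pe^{-nV/2}$ with $P$ a polynomial of
degree less than $n$. The substitution $x=\tan(\theta/2)$ turns
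\eqref{eq:ensemble} into the ensemble on the unit circle with potential
$V(x)-\log(1+x^2)$. So all continuous potentials on the circle are included.

We need two classical facts. For the first, pass to the circle and see
\cite[Chapter I]{ST}. For the second see \cite{Hardy}.
\begin{itemize}
\item[(E1)] The energy $\iint\log|x-y|^{-1}d\mu\,d\mu+\int V\,d\mu$ has a unique
minimizing probability measure $\mu$, the \emph{equilibrium measure}. With
$\Phi(z):=\int\log|z-y|\,d\mu(y)$, the function $\Phi(z)-\frac12\log(1+|z|^2)$
is continuous on the Riemann sphere. In particular $\mu$ has no atoms. For some
constant $c$ the function $V^0:=2\Phi+c$ satisfies $V^0\le V$ on $\R$ and
$V^0=V$ on $\supp\mu$, and these conditions characterize $\mu$.
\item[(E2)] The measures $n^{-1}K_n(x,x)\,dx$ converge weakly to $\mu$.
\end{itemize}
The potential $V^0$ also satisfies Assumption~\ref{ass:V}, and it has the same
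equilibrium measure. We write $K_n^0$ for its kernel. The distribution and
quantile functions of $\mu$ are
\[
F(x):=\mu((-\infty,x])\,,\qquad q(t):=\inf\{x:F(x)\ge t\}\,,\quad 0<t<1\,,
\]
and the quantity that decides universality is
\begin{equation}\label{eq:ratio}
R_h(t):=\frac{q(t+h)-q(t)}{q(t)-q(t-h)}\,.
\end{equation}

\subsection{Outline and summary of results.}
The scalar Riemann-Hilbert problem and the kernels $K_\nu$ are introduced in
\S~\ref{sec:rhp}. In \S~\ref{sec:limits} we prove that $K_n$ has a local limit
whenever the equilibrium problem has a nondegenerate one
(Theorem~\ref{thm:limit}). Nothing is assumed there about the support, which may
be a Cantor set.

In \S~\ref{sec:bulk} we work on an interval inside the support. We show that
universality is equivalent to $R_h\to1$ in measure (Theorem~\ref{thm:sine}).
More generally, the local statistics and the blow-ups of $\mu$ determine each
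other (Theorem~\ref{thm:classes}). Universality then follows for all Zygmund
potentials. It also follows along a sequence of logarithmic density one if $\mu$
has dimension one, and for doubling measures the converse holds.
Appendix~\ref{app:examples} contains the counterexamples that make the Zygmund
condition sharp.

Our limits hold in measure with respect to the energy, as in \cite{Lub3,LL2},
but the measure is $\mu$ instead of Lebesgue measure. We make no claim at an
individual energy, and the converse statements are proved only in the interior
of the support.

\subsection{Notation.}
We write $S(x):=\sin(\pi x)/(\pi x)$. The Hardy spaces of the upper and lower
half-planes are $H^2_\pm\subset L^2(\R)$; see \cite{Garnett} for the facts about
them that we use. Radon measures and point configurations carry the vague
topology, and $dx$ denotes Lebesgue measure. For a Radon measure $\nu$ on $\R$,
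$F_\nu$ is its distribution function normalized by $F_\nu(0)=0$, and
$q_\nu(s):=\inf\{x:F_\nu(x)\ge s\}$. The letter $C$ denotes constants that may
change from line to line.

Operators are identified with their kernels, and $\tr_EK:=\tr(1_EK1_E)$. We say
that $K_j\to K$ \emph{locally} on an open set $U$ if $1_E(K_j-K)1_E\to0$ in
trace norm for all compact $E\subset U$. If $U$ is not mentioned it is $\R$.
Local convergence implies convergence in law of the determinantal processes
\cite{Sosh}. We will use the following fact \cite[Chapter 2]{Simon}.
\begin{itemize}
\item[(T)] If positive operators $A_j$ converge weakly to $A$, then
$\tr A\le\liminf\tr A_j$. If moreover $\tr A_j\to\tr A<\infty$, then $A_j\to A$
in trace norm.
\end{itemize}

\section{The Scalar Riemann-Hilbert Problem Attached to a Measure}
\label{sec:rhp}
Let $\nu$ be a Radon measure on $\R$.
\begin{rhp}
Find a pair of scalar functions $f_\pm$ with the properties:
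\begin{itemize}
\item[]{\bf Analyticity.} $f_+\in H^2_+$ and $f_-\in H^2_-$.
\item[]{\bf Jump Condition.} $f_+(x)=e^{2\pi iF_\nu(x)}f_-(x)$ for almost all
$x\in\R$.
\end{itemize}
\end{rhp}
We represent a solution by the single function $f=e^{\mp i\pi F_\nu}f_\pm$. The
solutions then form the closed subspace
\begin{equation}\label{eq:H}
\HH_\nu:=\{f\in L^2(\R):\ e^{i\pi F_\nu}f\in H^2_+\,,\ e^{-i\pi F_\nu}f\in H^2_-\}\,,
\end{equation}
and $K_\nu$ denotes the orthogonal projection onto it. This space is invariant
under complex conjugation, and its definition is covariant under increasing
affine maps.

The projections onto $e^{\mp i\pi F_\nu}H^2_\pm$ add up to $1+A_\nu$, where
$A_\nu$ is the principal value integral operator given below. Hence, as a strong
limit,
\begin{equation}\label{eq:explicit}
K_\nu=\lim_{k\to\infty}\left(\frac{1+A_\nu}{2}\right)^k\,,\qquad
A_\nu(x,y)=\frac{\sin\pi(F_\nu(x)-F_\nu(y))}{\pi(x-y)}\,.
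\end{equation}
In particular $K_\nu$ depends measurably on $\nu$. For $\nu=dx$ the space
\eqref{eq:H} is the Paley-Wiener space and $K_\nu(x,y)=S(x-y)$.

For $R\ge1$ put $\Phi_R(z):=\int_{(-R,R)}\log|z-y|\,d\nu(y)$. We will often use
Jensen's inequality for a measure $\sigma$ of mass $m>0$ in the form
\begin{equation}\label{eq:jensen}
\exp\left(p\int\log u\,d\sigma\right)\le\frac1m\int u^{pm}\,d\sigma\,.
\end{equation}

\begin{prop}\label{prop:H}
The spaces $\HH_\nu$ have the following properties.
\begin{itemize}
\item[(i)] For $f\in\HH_\nu$ there is a function $\tilde f$ analytic in $|z|<R$
such that $f=\tilde fe^{-\Phi_R}$ on $(-R,R)$ and
$|f_\pm|=|\tilde f|e^{-\Phi_R}$ in the two half-discs. For an orthonormal family
$(f_k)$ and $r<R$, the sum $\sum_k|\tilde f_k|^2$ is bounded on $|z|\le r$ in
terms of $r$, $R$, and an upper bound for $\nu((-R,R))$. Thus
$K_\nu(x,y)=L(x,y)e^{-\Phi_R(x)-\Phi_R(y)}$ on $(-R,R)^2$, with $L$ real
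analytic.
\item[(ii)] If $\nu$ has no atoms and $\HH_\nu\ne\{0\}$, then $K_\nu$ is locally
trace class, $L(x,x)>0$, and the kernel $(x-y)K_\nu(x,y)$ has rank at most two.
\item[(iii)] The range of $K_n^0$ is contained in $\HH_{n\mu}$.
\end{itemize}
\end{prop}
\begin{proof}
Let $h(z):=\int_{(-R,R)}\log(z-y)\,d\nu(y)$. The function $e^h$ is bounded in
each half-disc, with boundary values $\exp(\Phi_R\pm i\pi(c-F_\nu))$ for a real
constant $c$. So the two functions $e^{\mp i\pi c}e^hf_\pm$ have the same $L^2$
boundary value $fe^{\Phi_R}$. By Morera's theorem they join to form $\tilde f$.
Bessel's inequality in $H^2_\pm$ gives
\[
\sum_k|\tilde f_k(z)|^2\le\frac{(2R)^{2\nu((-R,R))}}{4\pi|\Im z|}\,.
\]
The logarithm of each partial sum is subharmonic, and $\log|\Im z|$ is locally
integrable. Averaging over small discs proves (i).

If $\nu$ has no atoms, then $e^{-\Phi_R}\in L^2_{\rm loc}$ by \eqref{eq:jensen}
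applied on short intervals. So $K_\nu$ is locally trace class. If
$\tilde f(x_0)=0$ at a real point, then $f/(x-x_0)\in L^2$, and this function
lies in $\HH_\nu$ by Smirnov's theorem. Repeated division shows that
$L(x_0,x_0)>0$.

For $z=\pm i$ we have $f/(x-z)\in\HH_\nu$ whenever $f_\pm(z)=0$. Hence
$(1-K_\nu)(x-z)^{-1}K_\nu$ has rank at most one, and the commutator of $K_\nu$
with $(x-i)^{-1}$ has rank at most two. Up to sign its kernel is
$(x-y)K_\nu(x,y)/((x-i)(y-i))$, which proves (ii). This passage from division to
rank two goes back to de Branges; see \cite{BR}. It applies equally to $K_n$.

Finally, let $\deg P<n$. By (E1), $P(z)\exp(-n\int\log(z-y)\,d\mu(y))$ is
$O((1+|z|)^{-1})$ in both half-planes. Its boundary values are constant
multiples of $e^{\pm i\pi nF}Pe^{-n\Phi}$, which proves (iii).
\end{proof}

\begin{prop}\label{prop:compact}
Let $\nu_j\to\nu$, and let $K_j$ be orthogonal projections with real kernels
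onto subspaces of $\HH_{\nu_j}$. If $K_j\to K$ weakly, then $0\le K\le K_\nu$,
and $K_j\to K$ locally on $U:=\{x:\nu(\{x\})<1/4\}$.
\end{prop}
\begin{proof}
We may pass to subsequences. Then $e^{i\pi F_{\nu_j}}$ converges almost
everywhere to a constant multiple of $e^{i\pi F_\nu}$. The range of $K_j$ is
orthogonal to $e^{\mp i\pi F_{\nu_j}}H^2_\mp$, so the range of $K$ is orthogonal
to $e^{\mp i\pi F_\nu}H^2_\mp$. Since $0\le K\le1$, this gives $K\le K_\nu$.

Choose $R$ so that $\pm R$ are not atoms of $\nu$, and write
$K_j(x,y)=L_j(x,y)e^{-\Phi_{j,R}(x)-\Phi_{j,R}(y)}$. By
Proposition~\ref{prop:H}(i) and Montel's theorem we may assume that $L_j$
converges locally uniformly. Also $\Phi_{j,R}\to\Phi_R$ in $L^1_{\rm loc}(\R)$.
Each point of $U$ has a neighborhood whose $\nu_j$-mass is less than $1/4$ for
large $j$. So \eqref{eq:jensen} bounds $e^{-3\Phi_{j,R}}$ in
$L^1_{\rm loc}(U)$, and $e^{-\Phi_{j,R}}\to e^{-\Phi_R}$ in $L^2_{\rm loc}(U)$.
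Therefore the kernels converge in $L^2$ on compact subsets of
$(U\cap(-R,R))^2$, together with their traces. Now apply (T).
\end{proof}

\section{Local Limits for Arbitrary Continuous Potentials}
\label{sec:limits}
\subsection{Asymptotic behavior of the kernel near a typical point.}
\label{sec:limitstatements}
Fix a compact interval $T\subset(0,1)$. For $t\in T$ put
$\ell:=q(t+1/n)-q(t)$, and define the blow-ups
\begin{equation}\label{eq:blowup}
\begin{gathered}
\nu_{n,t}(E):=n\mu(q(t)+\ell E)\,,\qquad
g_{n,t}(x):=e^{-n(V-V^0)(q(t)+\ell x)}\,,\\
K_{n,t}(x,y):=\ell K_n(q(t)+\ell x,q(t)+\ell y)\,.
\end{gathered}
\end{equation}
Define $K^0_{n,t}$ likewise. The functions $g_{n,t}$ take values in $[0,1]$, and
we give them the topology of local convergence in measure. With $t$ uniformly
distributed on $T$, the objects \eqref{eq:blowup} are random variables.

Call $\nu$ \emph{admissible} if it has no atoms and gives infinite mass to both
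half-lines. Call a pair $(\nu,g)$ admissible if in addition $0<g\le1$ almost
everywhere. For such a pair let $K_{\nu,g}$ be the orthogonal projection onto
the closure of $\sqrt g\,\HH_\nu$.

\begin{theorem}\label{thm:limit}
Suppose that, along a sequence $\NN$ of integers, $(\nu_{n,t},g_{n,t})$
converges in law to a random pair $(\nu,g)$ that is almost surely admissible.
Then, along $\NN$,
\[
(\nu_{n,t},g_{n,t},K_{n,t})\longrightarrow(\nu,g,K_{\nu,g})\qquad\text{in law}\,,
\]
where the kernels carry the topology of local convergence. Moreover,
$K_{\nu,g}$ has infinite rank almost surely, and $\E\tr_{[0,1]}K_{\nu,g}=1$.
\end{theorem}

\begin{remark}
For absolutely continuous $\mu$, Lebesgue's differentiation theorem gives
$(\nu,g)=(dx,1)$, and the limit is the sine kernel. The theorem is aimed at
singular $\mu$. For instance, let $\mu$ be the middle-third Cantor measure, and
let $V=2\Phi+\dist(\cdot,\supp\mu)^{\log2/\log3}$. Self-similarity gives the
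hypothesis along $n=2^k$, with $\nu$ an unbounded Cantor measure seen from a
typical point.
\end{remark}

\subsection{Counting eigenvalues.}
\subsubsection{Rings of small mass.}
By a \emph{ring} we mean a set $A=\{x\in\R:r\le|x-p|\le R\}$ with $p\in\R$ and
$0\le r<R$. Its enlargement is $A^*:=\{x\in\R:r/8<|x-p|<8R\}$. The next lemma is
the basic estimate of the paper.

\begin{lemma}\label{lem:ring}
If $n\mu(A^*)\le1/4$, then $\tr_AK_n^0\le C$, where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Take $p=0$. Let $\sigma$ be the restriction of $n\mu$ to $A^*$, and let
$\phi(z):=\int\log|z-y|\,d\sigma(y)$. In the annulus
$\Omega=\{r/8<|z|<8R\}$ the function $n\Phi-\phi$ is harmonic. It therefore
equals $\vartheta\log|z|+\Re H(z)$, with $\vartheta$ real and $H$ analytic. Put
\[
v(s):=\exp\left(-2\int\log\max(s,|y|)\,d\sigma(y)\right)\,.
\]
Since $\sigma$ has mass at most $1/4$, we have
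\begin{equation}\label{eq:v}
2^{-1/2}v(s)\le v(2s)\le v(s)\,,\qquad
e^{-2\phi(z)}\ge2^{-1/2}v(|z|)\,,\qquad
\int_{s\le|x|\le2s}e^{-2\phi}\,dx\le Csv(s)\,.
\end{equation}
For the last inequality, note that $\max(|x|,|y|)/|x-y|\le1+|x|/|x-y|$. By
\eqref{eq:jensen}, $e^{-2\phi(x)}/v(|x|)$ is then at most an average over $y$ of
$(1+|x|/|x-y|)^{1/2}$. The integral of the latter over the shell is at most $Cs$.

Let $f=Pe^{-n\Phi}$ with $\deg P<n$, and expand
$Pe^{-H}=\sum_{k\in\mathbb Z}c_kz^k$ in $\Omega$. The measure $dA/|z|$, where
$dA$ is area, is a Carleson measure in both half-planes with an absolute
constant. Proposition~\ref{prop:H}(iii) and \eqref{eq:v} therefore give
\[
\sum_k|c_k|^2a_k\le C\iint_\Omega|P|^2e^{-2n\Phi}\frac{dA}{|z|}\le C\|f\|^2\,,
\qquad a_k:=\int_{r/8}^{8R}s^{2(k-\vartheta)}v(s)\,ds\in(0,\infty]\,.
\]
Since $K_n^0(x,x)=\sup|f(x)|^2/\|f\|^2$, the Cauchy-Schwarz inequality yields
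\begin{equation}\label{eq:laurent}
K_n^0(x,x)\le C\sum_ka_k^{-1}|x|^{2(k-\vartheta)}e^{-2\phi(x)}\,,\qquad x\in A^*\,.
\end{equation}

Cover $A\setminus\{0\}$ by the shells $s\le|x|\le2s$ with $s=2^{-j}R>r/2$,
$j\ge1$. Let $\gamma:=2(k-\vartheta)$. On such a shell
$|x|^\gamma\le2^{-|\gamma|}y^\gamma$, for all $y\in[4s,8s]$ if $\gamma\ge0$, and
for all $y\in[s/4,s/2]$ if $\gamma<0$. By \eqref{eq:v},
\[
\int_{s\le|x|\le2s}|x|^\gamma e^{-2\phi}\,dx\le
C2^{-|\gamma|}\int_{s/4}^{8s}y^\gamma v(y)\,dy\,.
\]
The intervals $[s/4,8s]$ lie in $[r/8,8R]$ and have bounded overlap. So the
$k$th term of \eqref{eq:laurent} contributes at most $C2^{-2|k-\vartheta|}$ to
$\tr_AK_n^0$. Summing over $k$ completes the proof.
\end{proof}

Because $R/r$ is unrestricted, few rings are needed to cover an interval.
\begin{lemma}\label{lem:cover}
Let $X\subset\R$ consist of $N\ge2$ points. Then $[\min X,\max X]$ is covered by
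at most $CN$ rings $A$ with $A^*\cap X=\emptyset$, where $C$ is an absolute
constant.
\end{lemma}
\begin{proof}
Call the bounded components of $\R\setminus X$ gaps. For $p\in X$ and
$k\in\mathbb Z$, let $E_{p,k}$ be the set of $x\in[\min X,\max X]$ with
$2^k\le|x-p|=\dist(x,X)\le2^{k+1}$. It is nonempty exactly when $p$ is an
endpoint of a gap of length at least $2^{k+1}$. We consider only such pairs
$(p,k)$. Call a pair \emph{crowded} if $2^{k-3}<|y-p|<2^{k+4}$ for some
$y\in X$.

For fixed $p$, take a maximal run $k_1\le k\le k_2$ of uncrowded pairs, with
$k_1=-\infty$ allowed. The corresponding sets $E_{p,k}$ are covered by one ring
of the required kind, centered at $p$ with radii $2^{k_1}$ and $2^{k_2+1}$. The
ring with $k_1=-\infty$ also covers $p$. For a crowded pair, $E_{p,k}$ is
covered by at most $C$ rings with $r=0$, $R=2^{k-3}$, and center in $E_{p,k}$.
So it suffices to show that there are at most $CN$ crowded pairs.

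For a crowded pair choose $y$, and charge each gap $G$ between $p$ and $y$ the
amount $8|G|2^{-k}$. These charges add up to at least $1$. A given gap $G$ is
charged at level $k$ only if $|G|<2^{k+4}$. It is then charged by at most $C$
points $p$, since each lies within $2^{k+4}$ of $G$ and ends a gap of length at
least $2^{k+1}$. Summing over $k$, each of the $N-1$ gaps receives a total
charge of at most $C$.
\end{proof}

\subsubsection{No eigenvalues are lost in the limit.}
For fixed $i$ and $x$, the set of $t$ with $q(t+i/n)\le x<q(t+(i+1)/n)$ is an
interval of length $1/n$ at distance $O(1/n)$ from $F(x)$. So Fubini's theorem
and (E2) give
\begin{equation}\label{eq:mean}
\frac1{|T|}\int_T\tr_{[q(t+i/n),\,q(t+(i+1)/n)]}K_n\,dt\longrightarrow1\,,
\end{equation}
and the same holds for $K_n^0$.

\begin{prop}\label{prop:UI}
Under the hypothesis of Theorem~\ref{thm:limit}, the functions
$m_n(t):=\tr_{[0,1]}K^0_{n,t}$, $n\in\NN$, are uniformly integrable on $T$.
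\end{prop}
\begin{proof}
Call the intervals $[q(i/n),q((i+1)/n)]$ with $\dist(i/n,T)\le1/n$ cells. Each
interval $[q(t),q(t+1/n)]$ lies in two consecutive cells. So it suffices to
find, for each $\eta>0$, an $\epsilon>0$ such that
\begin{equation}\label{eq:UI}
\tr_JK_n^0\le C\eta n
\end{equation}
for all large $n\in\NN$ and all unions $J$ of at most $\epsilon n$ cells, with
$C$ absolute.

Choose $[a,b]\subset(0,1)$ containing $T$ in its interior, with $b-a<|T|+\eta$.
Put $D:=[q(a),q(b)]$. As $q$ is strictly increasing, there is a $d>0$ with
$\dist(J,\R\setminus D)\ge d$ for large $n$.

Fix an integer $L>1/\eta$. Let $W_t:=[q(t),q(t+L/n)]$, and let $3W_t$ be the
concentric interval of triple length. Then $n\mu(3W_t)=\nu_{n,t}([-y,2y])$ with
$y=q_{\nu_{n,t}}(L)$. These random variables are tight, because $\nu$ is
admissible. So for some $\Lambda$, and all large $n$, the set of $t\in T$ with
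$n\mu(3W_t)>\Lambda$ has measure less than $\eta$. By averaging over translates,
some arithmetic progression of step $L/n$ has at most $\eta n/L$ points in this
set.

For $t\in T$ in this progression call $W_t$ a block, and call it \emph{safe} if
$3W_t\cap J=\emptyset$. If a block is not safe and $n\mu(3W_t)\le\Lambda$, then
its image under $nF$ lies within distance $\Lambda$ of $nF(J)$. Such blocks have
total $n\mu$-mass at most $(2\Lambda+1)\epsilon n$. Take
$\epsilon:=\eta/(2\Lambda+1)$. For large $n$, the part of $D$ outside the safe
blocks then has $n\mu$-mass at most $4\eta n$.

Let $X$ consist of the endpoints of $D$ and of the blocks, a fixed grid in $D$
of mesh at most $d/2$, and those points $q(i/(8n))\in D$ that are outside the
safe blocks. For large $n$ it has at most $C\eta n$ points. Each gap of $X$
either lies in a safe block or has $n\mu$-mass at most $1/8$.

Let $A$ be a ring from Lemma~\ref{lem:cover} that contains a point $x\in J$. The
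set $A^*$ consists of two intervals that miss $X$. Each is longer than $7R$ and
is at distance at most $2R$ from $x$. One of them has $x$ in its closure, so
$7R<d/2$, and hence $A^*\subset D$. Neither interval can lie in a safe block
$W$, for then $x\in3W$. Thus $n\mu(A^*)\le1/4$, and Lemma~\ref{lem:ring} gives
\eqref{eq:UI}.
\end{proof}

\subsubsection{The density of the limiting projection.}
For an admissible pair let $\Sh_s(\nu,g)$ be the same pair in the affine
coordinate in which $q_\nu(s)$ and $q_\nu(s+1)$ become $0$ and $1$. Write
$\Sh:=\Sh_1$, so that $\Sh^i=\Sh_i$, and put $I_i:=[q_\nu(i),q_\nu(i+1)]$.

\begin{lemma}\label{lem:stationary}
The limit in Theorem~\ref{thm:limit} has an $\Sh$-invariant law. Almost surely
$q_\nu$ is continuous at every integer and $I_0=[0,1]$.
\end{lemma}
\begin{proof}
The map $\Sh_s$ takes the blow-up at $t$ to the blow-up at $t+s/n$, and the laws
of $t$ and $t+s/n$ differ by $O(1/n)$ in total variation. Also $\Sh_s$ is
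continuous at every admissible pair for which $q_\nu$ is continuous at $s$ and
$s+1$. So $\Sh_s$ preserves the law of $(\nu,g)$ whenever $q_\nu$ is almost
surely continuous on $s+\mathbb Z$. By Fubini's theorem this is so for almost
every $s$. Invariance under one such $\Sh_s$ gives the second assertion, and
then we may take $s=1$.
\end{proof}

\begin{prop}\label{prop:density}
If $\nu$ is a random admissible measure with $\Sh$-invariant law, then
$\E\tr_{I_0}K_\nu\le1$.
\end{prop}
\begin{proof}
Fix an integer $k\ge1$ and let $z_j:=q_\nu(jk/(k+1))$. We first show that
$f\in\HH_\nu$ is zero if $\tilde f$ vanishes at all the $z_j$. (The zeros of
$\tilde f$ do not depend on the radius used to define it.) Suppose that
$f\ne0$. Let $M(r)$ be the mean of $\log|f_\pm|$ over $|z|=r$, and let $N(r)$
count the zeros of $\tilde f$ in $|z|<r$. By Proposition~\ref{prop:H}(i) and
Jensen's formula,
\[
rM'(r)=N(r)-\nu((-r,r))\ge\frac1k\nu((-r,r))-1
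\]
for almost all $r$. So $M$ is eventually increasing. But the bound
$|f_\pm(z)|^2\le C/|\Im z|$ gives $M(r)\le C-\frac12\log r$, a contradiction.

Let $e_N(\nu)$ be the trace over $[q_\nu(0),q_\nu(k)]$ of the projection onto
those $f\in\HH_\nu$ with $\tilde f(z_j)=0$ for $|j|\le N$. These projections
decrease to zero and $K_\nu$ is locally trace class, so $e_N\to0$ almost surely.

Put $B_i:=\tr_{[q_\nu(ki),q_\nu(ki+k)]}K_\nu$. The conditions $\tilde f(z_j)=0$
for $-N\le j\le(k+1)L+N$ define a subspace of $\HH_\nu$ of codimension at most
$(k+1)L+2N+1$. Splitting $K_\nu$ accordingly, we find for each $\Lambda>0$ that
\[
\sum_{i=0}^{L-1}\min(B_i,\Lambda)\le(k+1)L+2N+1+
\sum_{i=0}^{L-1}\min(e_N(\Sh^{ki}\nu),\Lambda)\,.
\]
Take expectations, divide by $L$, and let $L$, $N$, and $\Lambda$ tend to
infinity in that order. The result is $k\,\E\tr_{I_0}K_\nu=\E B_0\le k+1$, and
$k$ is arbitrary.
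\end{proof}

\subsection{Proof of the theorem stated in \S~\ref{sec:limitstatements}.}
By Skorokhod's representation theorem and the existence of conditional
distributions, there are uniform variables $t_n$ on one probability space such
that $(\nu_{n,t_n},g_{n,t_n})\to(\nu,g)$ almost surely. It suffices to show that
every subsequence has a further subsequence along which
$K_{n,t_n}\to K_{\nu,g}$ locally, almost surely.

\subsubsection{The potential $V^0$.}
Let $m:=\tr_{[0,1]}K_\nu$ and $m_n:=m_n(t_n)$. By
Proposition~\ref{prop:compact}, $\limsup m_n\le m$ almost surely. By
Proposition~\ref{prop:UI}, $\E(m_n-m)_+\to0$. But $\E m_n\to1$ by
\eqref{eq:mean}, while $\E m\le1$ by Proposition~\ref{prop:density}. Hence
$\E m=1$ and $m_n\to m$ in $L^1$. Pass to a subsequence along which $m_n\to m$
almost surely.

Let $K$ be a weak limit point of $K^0_{n,t_n}$. Then $K_\nu-K$ is a positive
operator with zero trace over $[0,1]$. Its range consists of elements of
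$\HH_\nu$ that vanish on $[0,1]$, and these are zero by
Proposition~\ref{prop:H}(i). So $K^0_{n,t_n}\to K_\nu$ weakly. The convergence
is strong, because all these operators are projections.

The event that $K_\nu$ has finite rank is $\Sh$-invariant. On it the stationary
sequence $\tr_{I_i}K_\nu$ is summable, so $m=0$ almost surely there. Apply
Proposition~\ref{prop:density} to the law conditioned on the complementary
event. Since $\E m=1$, that event has probability one.

\subsubsection{The potential $V$.}
Let $W$ be the partial isometry in the polar decomposition of $\sqrt gK_\nu$.
Since $g>0$, we have $W^*W=K_\nu$ and $WW^*=K_{\nu,g}$. In particular
$K_{\nu,g}$ has infinite rank. The construction of $W$ is affinely covariant, so
Lemma~\ref{lem:stationary} gives, with Hilbert-Schmidt norms,
\begin{equation}\label{eq:transport}
\E\tr_{I_0}K_{\nu,g}=\sum_i\E\|1_{I_0}W1_{I_i}\|_2^2
=\sum_i\E\|1_{I_{-i}}W1_{I_0}\|_2^2=\E\tr_{I_0}K_\nu=1\,.
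\end{equation}

If $f\in\HH_\nu$, then $\sqrt{g_{n,t_n}}K^0_{n,t_n}f$ lies in the range of
$K_{n,t_n}$ and converges to $\sqrt gf$. Hence every weak limit point $K$ of
$K_{n,t_n}$ satisfies $K\ge K_{\nu,g}$.

Let $\tau_{n,i}$ be the trace in \eqref{eq:mean} at $t=t_n$. It is the trace of
$K_{n,t_n}$ over an interval that converges to $I_i$. By (T),
$\liminf\tau_{n,i}\ge\tr_{I_i}K_{\nu,g}$ almost surely. By \eqref{eq:mean} and
\eqref{eq:transport}, $\E\tau_{n,i}\to1=\E\tr_{I_i}K_{\nu,g}$. It follows that
$\tau_{n,i}\to\tr_{I_i}K_{\nu,g}$ in $L^1$. Along a further subsequence this
convergence holds almost surely for all $i$. Then (T) shows first that
$K=K_{\nu,g}$, and then that the convergence is local. This proves
Theorem~\ref{thm:limit}.

\section{Necessary and Sufficient Conditions in the Bulk}
\label{sec:bulk}
\subsection{Characterization of the sine process and of the other limits.}
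\label{sec:bulkstatements}
In this section $\Delta$ is a compact interval in the interior of $\supp\mu$,
and $T:=F(\Delta)$. Then $q$ is continuous near $T$, and $g_{n,t}\to1$ uniformly
in $t\in T$.

An \emph{unfolding} is any sequence of increasing homeomorphisms
$G_n:\Delta\to T$. The usual choices are $F$ and the normalized expected
counting function. We say that \emph{universality holds} on $\Delta$, along
$\NN$ and for this unfolding, if the law of the point process
\[
\{n(G_n(x_j)-t):x_j\in\Delta\}
\]
converges to the law of the sine process, in measure with respect to $t\in T$.
The range $T$ is dictated by (E2), since the sine process has unit density.

\subsubsection{General theorems.}
\begin{theorem}\label{thm:sine}
For every $V$ satisfying Assumption~\ref{ass:V} and every sequence $\NN$, the
following are equivalent.
\begin{itemize}
\item[(a)] For each integer $M\ge1$, $R_{1/(Mn)}\to1$ in measure on $T$ along
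$\NN$.
\item[(b)] Universality holds on $\Delta$ along $\NN$ for the unfolding $G_n=F$.
\item[(c)] Universality holds on $\Delta$ along $\NN$ for some unfolding.
\end{itemize}
In this case $K_{n,t}(x,y)\to S(x-y)$ locally, in measure with respect to $t$.
In particular, universality holds along the full sequence if and only if
\begin{equation}\label{eq:criterion}
\frac{q(t+h)-q(t)}{q(t)-q(t-h)}\longrightarrow1\quad\text{in measure on $T$ as $h\downarrow0$}\,.
\end{equation}
\end{theorem}

The uniform version of \eqref{eq:criterion} defines the symmetric homeomorphisms
of Gardiner and Sullivan \cite{GS}, which can be purely singular.

The sine process is one case of a general correspondence. Let $\mathbb P_{n,t}$
be the law of $\{n(F(x_j)-t):1\le j\le n\}$. Let $\mathcal M$ be the set of
admissible measures with full support and $\nu([0,1])=1$. For
$\nu\in\mathcal M$, let $\mathbb P_\nu$ be the law of the image under $F_\nu$ of
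the determinantal process with kernel $K_\nu$.

\begin{theorem}\label{thm:classes}
Let $\nu$ be a random element of $\mathcal M$, and let $t$ be uniform on $T$.
Along any sequence $\NN$ the following are equivalent.
\begin{itemize}
\item[(a)] $\nu_{n,t}\to\nu$ in law.
\item[(b)] $K_\nu$ has rank at least two almost surely, and the random
probability measure $\mathbb P_{n,t}$ converges in law to $\mathbb P_\nu$.
\end{itemize}
The map $\nu\mapsto\mathbb P_\nu$ is injective on the set of $\nu\in\mathcal M$
for which $K_\nu$ has rank at least two.
\end{theorem}

\subsubsection{More specific potentials.}
\begin{corollary}[Smoothness threshold]\label{cor:zygmund}
If $|V(x+h)-2V(x)+V(x-h)|\le C|h|$ in a neighborhood of $\Delta$, then
universality holds on $\Delta$ along the full sequence. This is sharp in two
senses.
\begin{itemize}
\item[(i)] For every $\alpha<1$ there is a locally $C^\alpha$ potential with
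$\supp\mu=[0,1]$ for which universality fails on every $\Delta$, along every
sequence, and for every unfolding.
\item[(ii)] Let $\omega$ be positive and nondecreasing, with
$\omega(h)/h\to\infty$ as $h\downarrow0$. Then there is a potential on the
circle, with modulus of continuity at most $\omega$ and with no gaps in
$\supp\mu$, for which universality along the full sequence fails on every arc
and for every unfolding.
\end{itemize}
\end{corollary}
\begin{proof}
The examples are given in Appendix~\ref{app:examples}. For the first assertion,
recall that $V=2\Phi+c$ near $\Delta$. So $F$ differs there by an analytic
function from a multiple of the Hilbert transform of a smooth cutoff of $V$. The
Hilbert transform preserves the Zygmund class \cite{Zygmund}, so $F$ is in that
class near $\Delta$. Its difference quotients $Q(r):=(F(x+r)-F(x))/r$ therefore
obey the standard estimate
\begin{equation}\label{eq:slopes}
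|Q(r)-Q(r')|\le C\left(1+\bigl|\log|r/r'|\bigr|\right)
\end{equation}
for small $r,r'$ of either sign. Indeed, $Q(r)$ differs by $O(1)$ from the
$x$-derivative of a harmonic extension of $F$ at height $|r|$, and the second
derivatives of that extension at height $y$ are $O(1/y)$.

For $\mu$-almost all $x=q(t)$ the derivative $F'(x)$ exists in $(0,+\infty]$. If
it is finite, then $R_h(t)\to1$. If it is infinite, then the slopes
$Q_\pm:=h/|q(t\pm h)-q(t)|$ tend to infinity. By \eqref{eq:slopes},
\[
|Q_+-Q_-|\le C+C\,\frac{|Q_+-Q_-|}{\min(Q_+,Q_-)}\,.
\]
So $Q_+-Q_-$ stays bounded, and $R_h(t)=Q_-/Q_+\to1$. Thus \eqref{eq:criterion}
holds.
\end{proof}

The second case in this proof does occur, since a Zygmund distribution function
can be singular \cite{Kahane}.

We say that $\mu$ has \emph{dimension one} on $\Delta$ if, for every $\delta>0$,
\[
\mu\{x\in\Delta:\mu([x-r,x+r])>r^{1-\delta}\}\longrightarrow0\qquad\text{as $r\downarrow0$}\,.
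\]
This holds if $\mu$ vanishes on all subsets of $\Delta$ of Hausdorff dimension
less than one. In particular it holds if $V$ is $C^\alpha$ near $\Delta$ for
every $\alpha<1$. A set $\NN$ has \emph{logarithmic density one} if
$\sum_{n\in\NN,\,n\le N}1/n\sim\log N$.

\begin{corollary}[Dimension]\label{cor:dimension}
If $\mu$ has dimension one on $\Delta$, then universality holds on $\Delta$
along a set of logarithmic density one. The converse is true if $\mu$ is
doubling near $\Delta$, that is, if adjacent intervals of equal length have
comparable masses there.
\end{corollary}
\begin{proof}
We telescope an entropy over scales, as is common in fractal geometry (see, for
example, \cite{Hochman}). Extend $q$ from $T$ by $q(t+|T|)=q(t)+|\Delta|$. This
changes $R_h$ only within $h$ of the ends of $T$. Put
\[
D_h(t):=\frac{q(t+h)-q(t)}h\,,\qquad
\Psi_\lambda(h):=\int_T\log(\lambda+D_h)\,dt\,,\qquad
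\sigma(h):=\int_T\left(\frac{R_h-1}{R_h+1}\right)^2dt\,.
\]
The mean of $D_h$ over $T$ is $|\Delta|/|T|$, so $\Psi_\lambda\le C$ for
$0\le\lambda\le1$. Since $D_{2h}(t-h)$ is the average of $D_h(t-h)$ and
$D_h(t)$,
\begin{equation}\label{eq:telescope}
\Psi_\lambda(2h)-\Psi_\lambda(h)=-\frac12\int_T\log(1-u^2)\,dt\,,\qquad
u:=\frac{D_h(t)-D_h(t-h)}{2\lambda+D_h(t)+D_h(t-h)}\,.
\end{equation}
It follows that
$\sigma(h)\le18(\Psi_\lambda(2h)-\Psi_\lambda(h))+|\{t\in T:D_h<\lambda\}|$.

Take $\lambda=\epsilon^\delta$ and integrate over $[\epsilon,1]$ against $dh/h$.
The first term telescopes to at most $C+C\delta\log(1/\epsilon)$. The second is
at most $|\{D_h<h^\delta\}|$, which tends to zero with $h$ if $\mu$ has
dimension one. As $\delta$ is arbitrary,
\begin{equation}\label{eq:logmean}
\int_\epsilon^1\sigma(h)\,\frac{dh}h=o\left(\log\frac1\epsilon\right)\,.
\end{equation}

Let $d_n:=\int_T\dist(\nu_{n,t},dx)\,dt$, for a bounded metric giving the vague
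topology. Given $\eta>0$, there are $M$ and $\eta'>0$ with the following
property: for large $n$, if $\sigma(h/M)<\eta'$ for some $h\in[1/(n+1),1/n]$,
then $d_n<\eta$. Indeed, for most $t$ the monotone function $q$ is then nearly
affine on the points $t+jh/M$, $|j|\le M^2$. By \eqref{eq:logmean}, the set
$\{n:d_n\ge\eta\}$ has logarithmic density zero. A diagonal argument gives a set
of logarithmic density one along which $d_n\to0$, and this implies condition (a)
of Theorem~\ref{thm:sine}.

Conversely, universality along such a set implies that $d_n\to0$ along it (see
\S~\ref{sec:suff}), and this gives \eqref{eq:logmean}. If $\mu$ is doubling,
then $\log R_h$ is bounded except within $h$ of the ends of $T$, and
$|\log D_h|\le C\log(1/h)$ for small $h$. So \eqref{eq:telescope} gives
$\Psi_0(2h)-\Psi_0(h)\le C\sigma(h)+Ch\log(1/h)$. Telescoping again, we find an
$h\in[\epsilon,2\epsilon]$ with $\Psi_0(h)\ge-o(\log(1/\epsilon))$. Hence
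$D_h\ge h^\delta$ outside a set of measure $o(1)$. This says that
$\mu([x-\epsilon^{1+\delta},x+\epsilon^{1+\delta}])\le4\epsilon$ outside a set
of $\mu$-measure $o(1)$, so $\mu$ has dimension one.
\end{proof}

\subsection{Recovering the geometry from the statistics.}
\subsubsection{The change of variables must be asymptotically affine.}
\begin{prop}\label{prop:rigid}
Let each $K_j$ be either a kernel $K_n$ or a nonzero kernel $K_{\nu'}$ with
$\nu'$ admissible. Let $X_j$ be continuous strictly increasing real functions,
defined on intervals that exhaust $\R$. Suppose that the preimage under $X_j$ of
the process with kernel $K_j$ converges in law to the process with kernel
$K_\nu$, where $\nu$ is admissible and $K_\nu$ has rank at least two. Then,
locally uniformly,
\begin{equation}\label{eq:affine}
\frac{X_j(x)-X_j(0)}{X_j(1)-X_j(0)}\longrightarrow x\,.
\end{equation}
\end{prop}
\begin{proof}
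The number of points in a bounded interval is a sum of independent Bernoulli
variables \cite{HKPV}. So tightness of these numbers bounds their means, and
then all their moments. Hence the one- and two-point correlation measures
converge vaguely.

The measure $\rho:=K_\nu(x,x)\,dx$ has no atoms and has full support. After
composing $X_j$ with increasing maps that tend to the identity, we may therefore
assume that the preimage has intensity exactly $\rho$ on intervals exhausting
$\R$. This does not affect \eqref{eq:affine}. Put
\[
k_j(x,y):=\frac{K_j(X_j(x),X_j(y))}{\sqrt{K_j(X_j(x),X_j(x))K_j(X_j(y),X_j(y))}}\,,
\qquad k(x,y):=\frac{K_\nu(x,y)}{\sqrt{K_\nu(x,x)K_\nu(y,y)}}\,.
\]
Both are inner products of real unit vectors depending on $x$ and on $y$. By
Proposition~\ref{prop:H}, $k$ is real analytic. The convergence of the two-point
measures says that $k_j^2\to k^2$ weakly with respect to $\rho\otimes\rho$ on
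compact sets.

This convergence holds in measure. Indeed, the projections onto two unit vectors
with inner product $c$ differ by $(1-c^2)^{1/2}$ in norm, so
\[
|k_j(x,y)^2-k_j(x',y')^2|\le(1-k_j(x,x')^2)^{1/2}+(1-k_j(y,y')^2)^{1/2}\,.
\]
Average over $x,x'\in I$ and $y,y'\in I'$, where $I$ and $I'$ are short
intervals. The mean of $1-k_j^2$ over $I\times I$ tends to that of $1-k^2$, which
is small. So for large $j$ the mean oscillation of $k_j^2$ on $I\times I'$ is
small, and its mean is near that of $k^2$. Thus $|k_j|\to|k|$ in measure on
compact sets.

Now take $x_1<x_2<x_3<x_4$. Write $X_{ab}:=X_j(x_a)-X_j(x_b)$ and
$c_{ab}:=k_j(x_a,x_b)$. The antisymmetric matrix $(X_{ab}c_{ab})$ has rank at
most two, so its Pfaffian vanishes. Since
$X_{13}X_{24}=X_{12}X_{34}+X_{14}X_{23}$, this reads
\begin{equation}\label{eq:cross}
\frac{X_{12}X_{34}}{X_{14}X_{23}}\,(c_{12}c_{34}-c_{13}c_{24})
=c_{13}c_{24}-c_{14}c_{23}\,.
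\end{equation}
The same identity holds with $k$ in place of $k_j$ and $x_a$ in place of
$X_j(x_a)$.

Let the four points lie in an interval on which $k>0.95$. Outside a set of
quadruples of measure $o(1)$, all $|c_{ab}|$ exceed $0.9$. We can then change
the signs of the four unit vectors so that all $c_{ab}$ are positive. So
\eqref{eq:cross} holds with $|c_{ab}|$ in place of $c_{ab}$. For the kernel $k$,
the expression $c_{12}c_{34}-c_{13}c_{24}$ is a general $2\times2$ minor. It is
analytic and not identically zero, hence nonzero almost everywhere. Therefore
the cross-ratio of the $X_j(x_a)$ converges in measure to that of the $x_a$. A
cross-ratio is monotone in each of the four ordered points, so it converges for
every quadruple in such an interval.

Choose M\"obius maps $M_j$ so that $M_j\circ X_j$ fixes three nearby points. A
point is determined by its cross-ratio with three others. Moving along
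overlapping short intervals, we find that $M_j(X_j(x))\to x$ for all $x$. The
map $M_j\circ X_j$ is an orientation-preserving embedding of an interval in
$\R\cup\{\infty\}$. Its image eventually contains any given compact subset of
$\R$, and it omits $M_j(\infty)$. So $M_j(\infty)\to\infty$. The left side of
\eqref{eq:affine} is a cross-ratio of $X_j(x)$, $X_j(0)$, $X_j(1)$, and
$\infty$. Applying $M_j$ shows that it tends to $x$, and monotonicity makes the
convergence locally uniform.
\end{proof}

\subsubsection{The sine kernel requires a full unit of mass per particle.}
\begin{prop}\label{prop:lower}
Let $\nu_j\to\lambda$, and let $K_j$ be as in Proposition~\ref{prop:compact}. If
$K_j(x,y)^2\,dx\,dy\to S(x-y)^2\,dx\,dy$ vaguely, then $\lambda\ge dx$.
\end{prop}
\begin{proof}
Let $K$ be a weak limit point of $K_j$. By Proposition~\ref{prop:compact},
$0\le K\le K_\lambda$, and $K$ has a real kernel with $K(x,y)^2=S(x-y)^2$ almost
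everywhere. So $K(\cdot,y)\in\HH_\lambda$ for almost all $y$. Fix such a $y$.

The function $e^{i\pi x}S(x-y)$ is outer in $H^2_+$. It has the same modulus as
$e^{i\pi F_\lambda(x)}K(x,y)\in H^2_+$, so the quotient is inner. Squaring it,
we see that
\[
\Theta(x):=e^{2\pi i(F_\lambda(x)-x)}
\]
is the boundary value of an inner function. It has one-sided limits everywhere,
and by Lindel\"of's theorem the boundary value of a bounded analytic function
has no jumps. So $\Theta$ is continuous, and it extends analytically across $\R$
by reflection. Thus $\Theta=e^{2\pi i\psi}$ with $\psi$ real analytic and
nondecreasing. The function $F_\lambda(x)-x-\psi(x)$ is integer valued, so the
nonatomic part of $\lambda$ is $(1+\psi')\,dx$.
\end{proof}

\subsection{Proofs of theorems stated in \S~\ref{sec:bulkstatements}.}
\subsubsection{The general correspondence. Proof of Theorem~\ref{thm:classes}.}
Suppose (a). Theorem~\ref{thm:limit} applies with $g=1$. The law
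$\mathbb P_{n,t}$ is that of the image under $F_{\nu_{n,t}}$ of the process with
kernel $K_{n,t}$. Convergence to a measure without atoms implies locally uniform
convergence of distribution functions, so (b) follows.

Suppose (b). Choose uniform variables $t_n$, on one probability space with
$\nu$, such that $\mathbb P_{n,t_n}\to\mathbb P_\nu$ almost surely. Apply
Proposition~\ref{prop:rigid} with $X_n(x):=q(t_n+F_\nu(x)/n)$. Since
$F_\nu(1)=1$, \eqref{eq:affine} says that $q_{\nu_{n,t_n}}(F_\nu(x))\to x$. So
$\nu_{n,t_n}\to\nu$.

Finally, if $\mathbb P_{\nu'}=\mathbb P_\nu$, apply the same proposition to the
constant sequences $K_j=K_{\nu'}$ and $X_j=q_{\nu'}\circ F_\nu$. This gives
$\nu'=\nu$.

\subsubsection{Sufficiency in Theorem~\ref{thm:sine}.}\label{sec:suff}
We have
\[
q_{\nu_{n,t}}(s)=\frac{q(t+s/n)-q(t)}{q(t+1/n)-q(t)}\,,\qquad
R_h(t)=-\frac{q_{\nu_{n,t}}(nh)}{q_{\nu_{n,t}}(-nh)}\,.
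\]
Condition (a) says that neighboring increments of $q$ over steps $1/(Mn)$ are
asymptotically equal for most $t$. It implies that $q_{\nu_{n,t}}(s)\to s$ in
measure for rational $s$. By monotonicity, (a) is therefore equivalent to
\begin{equation}\label{eq:flat}
\nu_{n,t}\longrightarrow dx\quad\text{in measure on $T$ along $\NN$}\,.
\end{equation}
Taking $n=\lfloor1/h\rfloor$ shows that \eqref{eq:flat} for the full sequence is
equivalent to \eqref{eq:criterion}. By Theorems~\ref{thm:limit} and
\ref{thm:classes}, \eqref{eq:flat} implies (b) and the convergence of the
kernels. Clearly (b) implies (c).

\subsubsection{Necessity in Theorem~\ref{thm:sine}.}
Assume (c). It suffices to prove \eqref{eq:flat} along a further subsequence of
any given subsequence.

We first compare $K_n$ with $K_n^0$, in the manner of \cite{Lub1}. Since
$V^0\le V$, the Gram matrix of $1,x,\dots,x^{n-1}$ is larger for $V^0$, and its
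inverse is smaller. The weights agree on $\Delta$, so
$1_\Delta(K_n-K_n^0)1_\Delta\ge0$. By (E2) the trace of this operator is $o(n)$.

Passing to a subsequence, we may therefore assume two things for almost every
$t$. The process in (c) converges to the sine process, and the trace of
$K_n-K_n^0$ over $G_n^{-1}([t-R/n,t+R/n])$ tends to zero for every $R$. Fix such
a $t$ in the interior of $T$. Let $a_n$ be the affine map with
$a_n(0)=G_n^{-1}(t)$ and $a_n(1)=G_n^{-1}(t+1/n)$. By
Proposition~\ref{prop:rigid},
\begin{equation}\label{eq:unfoldaffine}
n(G_n(a_n(x))-t)\longrightarrow x\quad\text{locally uniformly}\,.
\end{equation}
So the process also converges to the sine process in the affine coordinate
given by $a_n$, together with its correlation measures. In that coordinate the
square of $K_n$, and hence that of $K_n^0$, converges vaguely to $S(x-y)^2$.

Let $\lambda_{n,t}$ be the image of $n\mu|_\Delta$ under $n(G_n-t)$. By
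\eqref{eq:unfoldaffine} and Proposition~\ref{prop:lower}, every vague limit
point of $\lambda_{n,t}$ dominates $dx$. On the other hand, Fubini's theorem
gives
\begin{equation}\label{eq:budget}
\int_T\lambda_{n,t}(I)\,dt\le|I|\,|T|
\end{equation}
for every bounded open interval $I$. For $\epsilon>0$, let $E_n$ be the set of
$t$ such that $\lambda_{n,t}((-R,R))\le R^3/\epsilon$ for all integers $R\ge1$.
By \eqref{eq:budget}, $|T\setminus E_n|\le4\epsilon$. By vague compactness,
$(|I|-\lambda_{n,t}(I))_+1_{E_n}(t)\to0$ for almost all $t$. Since $\epsilon$ is
arbitrary, $(|I|-\lambda_{n,t}(I))_+\to0$ in $L^1(T)$. Together with
\eqref{eq:budget} this shows that $\lambda_{n,t}(I)\to|I|$ in $L^1(T)$.

Put $\psi_n:=F\circ G_n^{-1}$, a homeomorphism of $T$. Along a further
subsequence we now have, for almost all $t$,
\[
n(\psi_n(t+1/n)-\psi_n(t))\longrightarrow1\,,\qquad
\nu_{n,\psi_n(t)}\longrightarrow dx\,.
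\]
By Egorov's theorem both limits are uniform on a set $T_\epsilon$ of measure at
least $|T|-\epsilon$. Some progression of step $1/n$ has at least
$n|T_\epsilon|$ points $t$ in $T_\epsilon$. The corresponding intervals
$[\psi_n(t),\psi_n(t+1/n)]$ do not overlap, and their total length is at least
$|T|-\epsilon-o(1)$. For $u$ in these intervals, $\nu_{n,u}\to dx$ uniformly.
This is \eqref{eq:flat}, and Theorem~\ref{thm:sine} is proved.

\appendix
\section{Potentials for Which Universality Fails}
\label{app:examples}
\subsection{H\"older potentials and a continuum of limits.}
We use a classical singular doubling measure (compare \cite{Kahane}). Fix
$0<p<1/3$. Let $\mu$ be the probability measure on $[0,1]$ that divides the mass
of each triadic interval among its three thirds in the proportions
$p,\,1-2p,\,p$. Adjacent triadic intervals of equal length have mass ratio $1$
or $(p/(1-2p))^{\pm1}$, so $\mu$ is doubling.

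The function $F$ is $C^\alpha$ with $3^{-\alpha}=1-2p$, and $\alpha\to1$ as
$p\to1/3$. By Privalov's theorem $\Phi$ is locally $C^\alpha$ as well. By (E1),
$\mu$ is the equilibrium measure of
\[
V(x):=2\int\log|x-y|\,d\mu(y)+\dist(x,[0,1])^2\,.
\]
Every interval $[q(t),q(t+1/n)]$ contains a triadic interval of at least one
sixth of its length. The first two thirds of that interval have masses in the
ratio $p/(1-2p)\ne1$. So $\nu_{n,t}$ stays outside a fixed neighborhood of $dx$,
and \eqref{eq:flat} fails along every sequence. This proves
Corollary~\ref{cor:zygmund}(i).

The doubling property makes the functions $F_{\nu_{n,t}}$ and their inverses
equicontinuous on compact sets. So every sequence has a subsequence along which
$\nu_{n,t}$ converges in law to a random $\nu\in\mathcal M$, and
Theorem~\ref{thm:classes} gives the limiting statistics. On each compact
interval $\nu$ is made of finitely many affine copies of $\mu$. Thus the best
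local H\"older exponent of $F_\nu$ is $\alpha$. By injectivity, different values
of $p$ produce disjoint families of limit laws $\mathbb P_\nu$, none of which is
the sine process.

\subsection{An arbitrary modulus of continuity.}
We work on the circle. The substitution $x=\tan(\theta/2)$ changes $R_h$ only by
a factor $1+o(1)$. Let $\kappa$ be an increasing homeomorphism of $\R$ such that
$\kappa(\theta)-\theta$ is $2\pi$-periodic, and suppose that its conjugate
function $V$ is continuous. Comparing Fourier coefficients shows that
\[
V(\theta)=2\int_{-\pi}^\pi\log|e^{i\theta}-e^{i\theta'}|\,\frac{d\kappa(\theta')}{2\pi}\,.
\]
So $d\kappa/2\pi$ is the equilibrium measure of $V$, and it has no gaps.

Starting from $\kappa_1(\theta)=\theta$, define smooth diffeomorphisms
\[
\kappa_{k+1}:=\kappa_k+\frac{\sin(n_k\kappa_k)}{2n_k}\,,
\]
where the integers $n_k$ are chosen successively. Since $\kappa_k'>0$,
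integration by parts shows that the Fourier coefficients of $e^{in\kappa_k}$ of
index $j\le0$ are $O((n+|j|)^{-3})$. So the conjugate function of
$\sin(n\kappa_k)$ is $-\cos(n\kappa_k)+O(1/n)$ in $C^1$. Hence the conjugate
function $v_k$ of $\kappa_{k+1}-\kappa_k$ has modulus of continuity at most
$C_k\min(h,1/n_k)$, with $C_k$ independent of $n_k$. Because
$\omega(h)/h\to\infty$, this is at most $2^{-k}\min(1,\omega(h))$ for all $h>0$
once $n_k$ is large.

Let $\chi$ be the inverse function of $u\mapsto u+\frac12\sin u$. Then
$\kappa_{k+1}^{-1}(s)=\kappa_k^{-1}(\chi(n_ks)/n_k)$. Take the $n_k$ to grow so
fast that the $\kappa_k$ and their inverses converge uniformly, to $\kappa$ and
$\kappa^{-1}$. Require also that $(\kappa_k^{-1})'$ vary by a factor $1+o(1)$
over distances $O(1/n_k)$, and that
\[
\|\kappa^{-1}-\kappa_{k+1}^{-1}\|_\infty=o\left(n_k^{-1}\min(\kappa_k^{-1})'\right)\,.
\]
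Then $V=\sum v_k$ is continuous, with modulus of continuity at most $\omega$.
Its quantile function is $q(t)=\kappa^{-1}(2\pi t)$, up to a translation in $t$.
Uniformly in $t$ we obtain
\[
R_{1/(2n_k)}(t)=\frac{\chi(s+\pi)-\chi(s)}{\chi(s)-\chi(s-\pi)}+o(1)\,,\qquad
s=2\pi n_kt\,.
\]
The fraction is a continuous periodic function of $s$, and it equals $1$ only
where $\sin\chi(s)=0$. So \eqref{eq:criterion} fails on every interval. This
proves Corollary~\ref{cor:zygmund}(ii).

\end{document}
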